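\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}\,}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Unvisited sites, isolated vertices, and the lower tail of the cover time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a simple random walk take $t$ steps on a discrete torus with $n$ sites, in dimension $d\ge3$, and let $g$ be the Green function of $\Z^d$ at the origin. We show that the logarithm of the probability that all sites have been visited is $-ne^{-t/(gn)}$, with a relative error that is exponentially small in $t/n$. This holds from $t$ a large multiple of $n$ up to and including the Gumbel window. In particular we obtain the sharp asymptotics for the probability of covering in a fraction $\gamma$ of the usual time, for every $\gamma\in(0,1)$. We also prove a conjecture of Goodman and den Hollander on the corresponding deviations of Brownian motion. The proofs treat unvisited sites as the isolated vertices of an inhomogeneous random graph.
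\end{abstract}

\section{Introduction}
\label{secintro}

The {\em cover time} of a finite graph is the number of steps a random walk needs in order to visit every vertex. A basic example is the discrete torus of dimension at least three, where the cover time is concentrated and has Gumbel fluctuations \cite{Belius}, and where the set of sites visited last has been examined closely \cite{MS,PRS}. The continuum counterpart is the time taken by Brownian motion to pass near every point of a torus \cite{DPR,GdH}.

We work with the following model. Fix $d\ge3$. For $N\in\N$ let $\T_N:=(\Z/N\Z)^d$ and $n:=N^d$. Let $(S_t)_{t\ge0}$ be discrete-time simple random walk on $\T_N$, started at the origin. Let $W_t$ be the number of sites not in $\{S_0,\ldots,S_t\}$, and let $\cC_N:=\min\{t:W_t=0\}$. Write $g$ for the expected number of visits of simple random walk on $\Z^d$ to its starting point, counting time zero. Then $\cC_N$ is typically close to $gn\log n$.

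Our concern is the probability that the walk finishes early. The mean of $W_t$ is about $ne^{-t/(gn)}$. If $W_t$ behaved like a Poisson variable even on very rare events, we would have
\begin{equation}
\log\Pr[\cC_N\le\gamma gn\log n]\sim-n^{1-\gamma},\qquad 0<\gamma<1.
\label{eqguess}
\end{equation}
Li, Shi and Xu \cite{LSX} proved this for $\gamma>(d+2)/(2d)$. For smaller $\gamma$ they determined the left side only up to a factor $n^{o(1)}$. There is reason for caution when $\gamma$ is small. If $\gamma<2/d$, the event in question is much less likely than a macroscopic distortion of the occupation measure of the walk, and the analogue of (\ref{eqguess}) for random interlacements is false.

In this paper we prove (\ref{eqguess}) for all $\gamma\in(0,1)$ (Theorem \ref{thcons}). It is a special case of an estimate for the generating function of $W_t$ that remains valid down to times linear in $n$ (Theorem \ref{thmain}). We also settle the conjecture of Goodman and den Hollander \cite{GdH} on the probability that Brownian motion leaves no large holes (Theorem \ref{thBM}).

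Our decomposition of the walk draws on the treatment by Penrose \cite{Penrose} of isolated vertices in inhomogeneous random graphs. There a vertex is conditioned to be isolated by altering only the points joined to it, and Poisson approximation follows because this seldom affects any other vertex. We cut the walk into short blocks and join each block to the sites it visits. Given the endpoints of the blocks, this is an inhomogeneous random graph whose isolated sites are the unvisited ones, and the same coupling is available.

The general estimate that we need is in Section \ref{secgen}. We construct the graph in Section \ref{secblocks}, and prove the theorems in Sections \ref{secproof} and \ref{secBM}.

\section{Results on cover times}
\label{secresults}

Given $N,t\in\N$, set
$$
u:=t/(gn),\qquad\alpha:=ne^{-u}.
$$
We take $0^0:=1$, so that $\E z^{W_t}=\Pr[\cC_N\le t]$ when $z=0$.

\begin{theo}
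\label{thmain}
There exist $c>0$ and $u_0<\infty$, depending only on $d$, such that whenever $u_0\le u\le2\log n$ and $z\in[0,1]$,
\begin{equation}
\left|\log\E z^{W_t}+(1-z)\alpha\right|\le e^{-cu}\alpha.
\label{eqmain}
\end{equation}
In particular, $|\log\Pr[\cC_N\le t]+\alpha|\le e^{-cu}\alpha$.
\end{theo}

The next result spells out some consequences.

\begin{theo}
\label{thcons}
(a) For every $\gamma\in(0,1)$, the relation (\ref{eqguess}) holds as $N\to\infty$.

(b) Suppose $t=t(N)$ is such that $u\to\infty$ and $\alpha\to\infty$. Then for every $a\in(0,1)$,
$$
\log\Pr[W_t\le a\alpha]\sim-(1-a+a\log a)\alpha.
$$

(c) The upper and lower limits as $N\to\infty$ of $-n^{-1}\log\Pr[\cC_N\le Kn]$ are both asymptotic to $e^{-K/g}$ as $K\to\infty$.
\end{theo}

Part (a) also holds for the walk in continuous time with unit jump rate. Indeed, when $t$ is of order $n\log n$, the number of jumps by time $t$ is within $t/(\log n)^2$ of $t$ except with probability at most $\exp(-n/(\log n)^4)$.

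We turn to Brownian motion $(X(t))_{t\ge0}$, with generator $\frac12\Delta$, on $\T:=\R^d/\Z^d$. Let $\omega_d$ be the volume of the unit ball, $\lambda_d$ its principal Dirichlet eigenvalue for $-\frac12\Delta$, and $\kappa_d:=2\pi^{d/2}/\Gamma(d/2-1)$ its Newtonian capacity. Set
$$
\phi=\phi(t):=\left(\frac{d\log t}{(d-2)\kappa_dt}\right)^{1/(d-2)},\qquad
J(r):=\frac{d(1-r^{d-2})}{d-2}.
$$
Fix a function $\rho=\rho(t)>0$ satisfying
\begin{equation}
\rho/\phi\to0,\qquad(\log t)^{1/d}\rho/\phi\to\infty\qquad(t\to\infty).
\label{eqrho}
\end{equation}
Let $O_t$ be the set of points at distance more than $\rho$ from $X[0,t]$. Let $v(t)$ be the largest volume of a component of $O_t$, and $\lambda(t)$ the principal Dirichlet eigenvalue of $O_t$. Let $\rho_{\rm in}(t)$ be the greatest distance from a point of $\T$ to $X[0,t]$. The $\eps$-cover time is $\cC^*_\eps:=\inf\{t:\rho_{\rm in}(t)\le\eps\}$.

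\begin{theo}
\label{thBM}
(a) Let $r\in(0,1)$. As $t\to\infty$, each of the events
$$
\{v(t)<\omega_d(r\phi)^d\},\qquad\{\lambda(t)\ge\lambda_d(r\phi)^{-2}\},\qquad\{\rho_{\rm in}(t)<r\phi\}
$$
has probability $\exp(-t^{J(r)+o(1)})$.

(b) Let $a\in(0,d)$. As $\eps\downarrow0$,
$$
\Pr[\cC^*_\eps<a\kappa_d^{-1}\eps^{2-d}\log(1/\eps)]=\exp(-\eps^{-(d-a)+o(1)}).
$$
\end{theo}

The four upper bounds in Theorem \ref{thBM} are proved in \cite[Section 1.5]{GdH}. It is conjectured in \cite[Section 1.6.1]{GdH} that all four are equalities, and our contribution is the matching lower bounds.

Let us compare Theorem \ref{thmain} with earlier work on the discrete problem. Taking $u=\log n+O(1)$ recovers the Gumbel limit of Belius \cite{Belius}. At the other end of the range, Benjamini, Gurel-Gurevich and Morris \cite{BGM} showed that covering a graph of bounded degree in linear time is exponentially unlikely, and Dubroff and Kahn \cite{DK} removed the condition on the degrees. Theorem \ref{thcons}(c) gives the exponential rate on the torus when the constant of linearity is large. Between these extremes, upper bounds with the correct exponent go back to \cite{CGPV,GdH}. To our knowledge the best previous results are those of \cite{LSX} described in Section \ref{secintro}.

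The sharp result of \cite{LSX} relies on a coupling with random interlacements from \cite{PRS}. One cannot expect such a comparison to reach $\gamma<2/d$. At the relevant level, the number of interlacement trajectories meeting a box of side $N$ is Poisson with mean of order $N^{d-2}\log N$. Multiplying this number by a large constant covers the box, and has probability $\exp(-O(N^{d-2}\log N))$. The walk has no such option. It can only move its time from one region to another, and by convexity this does not reduce the expected number of unvisited sites. Our upper bound is a quantitative form of this observation.

We do not optimize the constant $c$. It would be interesting to find the exact rate for fixed $K$ in Theorem \ref{thcons}(c), and to remove the $o(1)$ from the exponents in Theorem \ref{thBM}. In dimension two even the exponent in (\ref{eqguess}) is different; see \cite{CGPV}.

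\section{A general result on isolated vertices}
\label{secgen}

Let $V$ be a finite set, and let $A_1,\ldots,A_m$ be independent random subsets of $V$, not necessarily identically distributed. Form a bipartite graph by joining $x\in V$ to $i\in\{1,\ldots,m\}$ when $x\in A_i$. Let $I_x$ be the indicator that $x$ is isolated, and set $q_x:=\E I_x$ and $q_{xy}:=\E I_xI_y$.

Let $\sim$ be a symmetric reflexive relation on $V$ such that $x\sim y$ whenever $\Pr[x\in A_i]\,\Pr[y\in A_i]>0$ for some $i$. Write $N_x:=\{y:y\sim x\}$.

The bound in \cite[Theorem 3.1]{Penrose} is on total variation distance, so it says little about probabilities as small as $e^{-\alpha}$. We therefore estimate ratios, phrasing the proof in terms of a coupling like the one in that paper. The resulting inequalities are of known types. The lower bound in (\ref{eqgen}) is a weighted form of the Lov\'asz local lemma \cite{EL}, estimates like (\ref{eqtilt}) are a familiar by-product of that lemma \cite{HSS}, and the upper bound is of the kind due to Suen \cite{Suen} and Janson \cite{Janson}.

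\begin{theo}
\label{thgen}
Let $\theta_x\in[0,1]$ for $x\in V$. Set $\mu_x:=\theta_xq_x$ and $\Pi:=\prod_{x\in V}(1-\theta_xI_x)$. Suppose $\delta\in(0,1/10]$ and $\sum_{y\in N_x}\mu_y\le\delta$ for all $x\in V$. Then
\begin{equation}
-(1+5\delta)\sum_x\mu_x\le\log\E\Pi\le-\sum_x\mu_x+\sum_x\sum_{y\in N_x\setminus\{x\}}\theta_x\theta_yq_{xy},
\label{eqgen}
\end{equation}
and for every $x\in V$,
\begin{equation}
\E[I_x\Pi]\le2q_x\E\Pi.
\label{eqtilt}
\end{equation}
\end{theo}

\begin{proof}
Suppose $q_x>0$. Set $A_i^x:=A_i$ if $x\notin A_i$. Otherwise let $A_i^x$ be an independent sample from the law of $A_i$ given $x\notin A_i$. Then $(A_i^x)_{i\le m}$ has the law of $(A_i)_{i\le m}$ given $I_x=1$. Let $I_y^x$ be the indicator that $y$ is isolated in the new graph. Only the sets joined to $x$ have been altered, so $I_y^x=I_y$ almost surely for $y\notin N_x$. If $q_x=0$, simply put $I^x_y:=I_y$.

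For $S\subset V$ set $Z(S):=\E\prod_{y\in S}(1-\theta_yI_y)$, which is nonincreasing in $S$. For $x\notin S$,
\begin{equation}
Z(S)-Z(S\cup\{x\})=\mu_x\E\prod_{y\in S}(1-\theta_yI_y^x)\le\mu_xZ(S\setminus N_x).
\label{eqrec}
\end{equation}
Let $K:=1+2\delta$, so that $K(1-K\delta)\ge1$ and $K^2\le1+5\delta\le2$. We claim that
\begin{equation}
Z(S\setminus N_x)\le KZ(S),\qquad S\subset V,\ x\in V.
\label{eqratio}
\end{equation}
We use induction on $|S|$, the case $S=\emptyset$ being trivial. If $S'$ is a proper subset of $S$ and $y\notin S'$, then (\ref{eqrec}) and the inductive hypothesis give
\begin{equation}
Z(S'\cup\{y\})\ge(1-K\mu_y)Z(S').
\label{eqstep}
\end{equation}
Adding the elements of $S\cap N_x$ one at a time to $S\setminus N_x$, we obtain $Z(S)\ge(1-K\delta)Z(S\setminus N_x)$. This proves the claim.

Hence (\ref{eqstep}) holds for all $S'$ and $y\notin S'$. Since $\log(1-K\mu_y)\ge-K^2\mu_y$, the lower bound in (\ref{eqgen}) follows. Also $\E[I_x\Pi]\le q_xZ(V\setminus N_x)$, so (\ref{eqratio}) gives (\ref{eqtilt}).

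For the upper bound, let $x\notin S$ with $q_x>0$, and note that
$$
\prod_{y\in S}(1-\theta_yI^x_y)\ge\Big(1-\sum_{y\in S\cap N_x}\theta_yI_y^x\Big)\prod_{w\in S\setminus N_x}(1-\theta_wI_w).
$$
The variable $I_y^x$ has mean $q_{xy}/q_x$ and is independent of $(I_w)_{w\notin N_y}$. Using (\ref{eqratio}) twice,
$$
\E\Big[I_y^x\prod_{w\in S\setminus N_x}(1-\theta_wI_w)\Big]\le\frac{q_{xy}}{q_x}Z(S\setminus(N_x\cup N_y))\le\frac{2q_{xy}}{q_x}Z(S).
$$
The equality in (\ref{eqrec}) therefore yields
$$
Z(S\cup\{x\})\le Z(S)\exp\Big(-\mu_x+2\sum_{y\in S\cap N_x}\theta_x\theta_yq_{xy}\Big),
$$
which is also true if $q_x=0$. Now build up $V$ one element at a time. Each unordered pair appears once, and the result follows.
\end{proof}

Here is how Theorem \ref{thgen} will be used. We cut the walk into blocks whose diameter is a small power of $e^u$, and condition on the endpoints of the blocks. Conditioning on the endpoints of excursions is a standard device for cover times (see for example \cite{CGPV,MS}). The advantage of our blocks is that they are independent and identically distributed up to translation, so no mixing is needed in the upper bound.

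For that bound, we show that the average over $x$ of $-\log q_x$, omitting the endpoints, is at most about $u$, except with probability far smaller than $e^{-\alpha}$. We cannot control the individual $q_x$ at this level of probability. Instead we choose $\theta_x$ so as to replace the exponential function by its tangent at $u$. For the lower bound, we put $\theta_x=0$ in regions where the $q_x$ are unusually large. The few sites left unvisited there are dealt with by inserting short detours into the path.

\section{Construction of the random graph}
\label{secblocks}

In this section and the next, $c$ and $C$ denote positive finite constants that depend only on $d$ and may change from line to line. The same applies to the constants implicit in $O(\cdot)$. We write $|\cdot|$ for the $\ell_\infty$ distance on $\Z^d$ or $\T_N$, and also for cardinality.

We first consider a single block. Let $D$ be a large integer and $Q:=[-D,D]^d\cap\Z^d$. Run simple random walk on $\Z^d$ from $0$ until the time $\sigma$ at which it leaves $Q$. Set
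$$
\tau:=\E\sigma,\qquad A:=\{S_0,\ldots,S_{\sigma-1}\},\qquad p(x):=\Pr[x\in A\mid S_\sigma].
$$
The exit point $S_\sigma$ determines $b:=S_{\sigma-1}$, its only neighbour in $Q$. Let $G(v,w)$ be the Green function of the walk killed on leaving $Q$. This is the total weight of paths in $Q$ from $v$ to $w$, where a path of length $j$ has weight $(2d)^{-j}$. Given $S_\sigma$, the path $(S_0,\ldots,S_{\sigma-1})$ is chosen from the paths in $Q$ from $0$ to $b$ with probability proportional to its weight.

We use the following standard facts; see \cite{LL}. The Green function of $\Z^d$ is at most $C(1+|v-w|)^{2-d}$. We have $cD^2\le\tau\le CD^2$ and $\E\exp(c\sigma/D^2)\le2$. A nonnegative harmonic function on a ball varies by at most a factor $C$ on the concentric ball of half the radius (the Harnack inequality).

\begin{lemm}
\label{lemblock}
There exists $\beta=\beta(d)\in(0,1/2]$ such that for all large $D$, with $\eps:=D^{-\beta}$,
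\begin{gather}
\tau/g\le\E|A|\le(1+C\eps)\tau/g,\label{eqrange}\\
\E\sum_xp(x)^2\le C\eps\tau,\label{eqsquare}\\
\E\sum_{x\in A}(1+|x-S_\sigma|)^{2-d}\le C\eps\tau.\label{eqexit}
\end{gather}
\end{lemm}

\begin{proof}
For the moment let $\beta\in(0,1/2]$ be arbitrary. Set $Q_0:=\{x\in Q:|x|\le(1-\eps)D\}$. Since $\Pr[x\in A]\le C(1+|x|)^{2-d}$ and $|Q\setminus Q_0|\le C\eps D^d$,
\begin{equation}
\E|A\setminus Q_0|\le C\eps\tau.
\label{eqlayer}
\end{equation}
We have $\tau=\sum_{x\in Q}\Pr[x\in A]G(x,x)$ and $G(x,x)\le g$. For $x\in Q_0$ we also have $G(x,x)\ge g-C(\eps D)^{2-d}\ge g-C\eps$. Together with (\ref{eqlayer}), this gives (\ref{eqrange}). Each $x\in Q_0$ contributes at most $(\eps D)^{-1}\le\eps$ to the sum in (\ref{eqexit}), so (\ref{eqexit}) follows as well.

Let $H(x,w)$ be the probability that the walk started at $x$ leaves $Q$ at $w$. By the strong Markov property,
$$
p(x)=\Pr[x\in A]\,H(x,S_\sigma)/H(0,S_\sigma).
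$$
Any $x\in Q_0$ is linked to $0$ by a Harnack chain of $O(\log(1/\eps))$ balls in $Q$, placed along the segment from $x$ to $0$. Hence $H(x,w)\le\eps^{-K}H(0,w)$, for some $K\ge1$ depending only on $d$. Therefore
$$
\E\sum_{x\in Q_0}p(x)^2\le\eps^{-K}\sum_{x\in Q}\Pr[x\in A]^2\le C\eps^{-K}D.
$$
Take $\beta:=1/(K+1)$, so that $\eps^{-K}D=\eps D^2$. The sites outside $Q_0$ are covered by (\ref{eqlayer}), and we have (\ref{eqsquare}).
\end{proof}

The next lemma says that a block can avoid any site other than its endpoints, and that doing so does not greatly hinder it from visiting another.

\begin{lemm}
\label{lemavoid}
There exists $c_*=c_*(d)\in(0,1]$ such that for all $D$, all values of $S_\sigma$, and all distinct $x,y\in\Z^d\setminus\{0,b\}$,
$$
p(x)\le1-c_*,\qquad\Pr[y\notin A\mid S_\sigma,\ x\notin A]\le(1-p(y))^{c_*}.
$$
\end{lemm}

\begin{proof}
We may assume $x,y\in Q$, since otherwise the relevant assertion is trivial. Let $G^x$ be the Green function for $Q\setminus\{x\}$, and let $v,w\in Q\setminus\{x\}$. Splitting a path at its first and last visits to $x$ gives
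$$
G(v,w)-G^x(v,w)=(2d)^{-2}G(x,x)\sum_{x',x''}G^x(v,x')G^x(x'',w),
$$
where $x'$ and $x''$ range over the neighbours of $x$ in $Q$. Any two such neighbours are joined by a path of length at most $4$ in $Q\setminus\{x\}$. Hence $G^x(v,x')\le(2d)^4G^x(v,x'')$. Moreover $G^x(v,x'')G^x(x'',w)/G^x(x'',x'')$ is the weight of those paths from $v$ to $w$ in $Q\setminus\{x\}$ that visit $x''$, so it is at most $G^x(v,w)$. Since all diagonal values are at most $g$, we conclude that $G(v,w)\le CG^x(v,w)$.

It follows that $1-p(x)=G^x(0,b)/G(0,b)\ge c$, and that
$$
\Pr[y\in A,\ x\notin A\mid S_\sigma]=\frac{G^x(0,y)G^x(y,b)}{G^x(y,y)G(0,b)}\ge c\,\frac{G(0,y)G(y,b)}{G(y,y)G(0,b)}=cp(y).
$$
So the conditional probability in the statement is at most $e^{-cp(y)}$. Finally $-\log(1-p(y))\le Cp(y)$, because $p(y)\le1-c$.
\end{proof}

We now return to the torus. Assume $u_0\le u\le2\log n$, where $u_0$ is as large as the estimates below require. Set
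$$
\zeta:=\min\left(\frac{c_*}{2d},\frac1{16d(d+1)}\right),\qquad D:=\lfloor e^{\zeta u}\rfloor,\qquad\eps:=D^{-\beta}.
$$
Then $u^2\eps=O(e^{-cu})$, and
\begin{equation}
D^{2d+2}\le e^{u/(8d)}\le N^{1/4},\qquad\alpha\ge e^{-u/2}.
\label{eqsizes}
\end{equation}

Let $\sigma_0:=0$ and $Y_0:=S_0$. For $i\ge1$, let $\sigma_i$ be the first time after $\sigma_{i-1}$ at which the walk is outside $Y_{i-1}+Q$, and set
$$
Y_i:=S_{\sigma_i},\qquad A_i:=\{S_s:\sigma_{i-1}\le s<\sigma_i\}.
$$
We call $Y_{i-1}$ and $S_{\sigma_i-1}$ the {\em endpoints} of block $i$. After translation, the blocks are independent copies of the block studied above.

Let $\cF$ be the $\sigma$-algebra generated by $(Y_i)_{i\ge0}$, and set $p_i(x):=\Pr[x\in A_i\mid\cF]$. Given $\cF$, the sets $A_i$ are independent. For any $m$ we may therefore apply Theorem \ref{thgen} to $A_1,\ldots,A_m$, conditionally on $\cF$, with $V=\T_N$ and with $x\sim y$ if $|x-y|\le2D$. From now on $q_x$ and $q_{xy}$ denote the conditional probabilities, so that $q_x=\prod_{i\le m}(1-p_i(x))$. Let $W^{(m)}$ be the number of isolated sites.

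Call a quantity {\em negligible} if it is $O(e^{-2\alpha-2u})$. By (\ref{eqsizes}), adding a negligible quantity to a number that is at least $e^{-2\alpha}$, or subtracting one from it, changes its logarithm by $O(e^{-u}\alpha)$. Also $nD^{-2d-2}\ge ne^{-u/4}$, which is at least $\max(\alpha e^{3u/4},e^{u/4})$. Hence
\begin{equation}
\exp(-cnD^{-2d-2})\ \mbox{ is negligible.}
\label{eqneg}
\end{equation}

Set $m_+:=\lceil(1+\eps)t/\tau\rceil$ and $m_-:=\lfloor(1-\eps)t/\tau\rfloor$, so that $m_\pm\tau=(1+O(\eps))gnu$. By Bernstein's inequality, the events $\{\sigma_{m_+}\le t\}$ and $\{\sigma_{m_-}>t\}$ have probability at most $\exp(-c\eps^2t/\tau)$, which is negligible by (\ref{eqneg}). Thus, outside an event of negligible probability,
\begin{equation}
W^{(m_+)}\le W_t\le W^{(m_-)}.
\label{eqsandwich}
\end{equation}

\begin{lemm}
\label{lemmoments}
Let $m=m_-$. For $j\in\{1,2\}$ and $x\in\T_N$,
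$$
\E[q_x^j]\le(1+O(e^{-cu}))e^{-ju}.
$$
\end{lemm}

\begin{proof}
Set $h:=\lceil N^{9/4}\rceil$ and $k:=\lceil N^{5/2}\rceil$. By (\ref{eqsizes}), each of $h/k$, $k\tau/n$ and $k/m$ is $O(\eps)$.

We first show that $(Y_i)$ mixes in $h$ steps. Some exit point $w$ of $Q$ has $H(0,w)\ge cD^{1-d}$. The same bound, with a smaller $c$, holds for an adjacent exit point on the same face. This is because $2dH(0,\cdot)$ is the value of $G(0,\cdot)$ at the neighbour in $Q$, and $G(0,\cdot)$ changes by a factor at most $2d$ between adjacent sites of $Q$. By symmetry, the difference of two independent copies of $S_\sigma$ equals any given unit vector with probability at least $cD^{2-2d}$. So every nontrivial Fourier coefficient $\chi$ of the law of $Y_1$ satisfies $|\chi|^2\le1-cD^{2-2d}N^{-2}$. By (\ref{eqsizes}), $|\chi|^h\le\exp(-cN^{1/(2d+2)})\le n^{-2}$. Fourier inversion now gives
\begin{equation}
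\Pr[Y_h=y]\ge(1-1/n)/n,\qquad y\in\T_N.
\label{eqmix}
\end{equation}

Next we bound the overlap between blocks. Summing the Gaussian upper bound for the walk on $\Z^d$ over translates shows that
$$
\sum_{s\le N^2}\Pr_w[S_s=x]\le C(1+|x-w|)^{2-d},\qquad\sup_{s\ge N^2}\Pr_w[S_s=x]\le C/n.
$$
Let $T$ be a stopping time. For $l\ge1$, the expected number of visits to $x$ before $T$ during $[lN^2,(l+1)N^2)$ is at most $\Pr_w[T>(l-1)N^2]\,CN^2/n$. So the expected total number of visits to $x$ before $T$ is at most $C(1+|x-w|)^{2-d}+C\E T/n$. Apply this to the walk from time $\sigma_i$ until time $\sigma_k$, and sum over $x\in A_i$. By (\ref{eqexit}),
\begin{equation}
\sum_{i'=i+1}^k\E|A_i\cap A_{i'}|\le C\eps\tau+C\tau\cdot k\tau/n\le C\eps\tau.
\label{eqoverlap}
\end{equation}

Given $\cF$, let $\hat A_i$ be the union of $j$ independent copies of $A_i$, chosen independently for different $i$. Then $\E[q_x^j]$ is the probability that $x\notin\bigcup_{i\le m}\hat A_i$. By (\ref{eqrange}) and (\ref{eqsquare}), $\E|\hat A_i|\ge(1-C\eps)j\tau/g$. For $i\ne i'$ we have $\E|\hat A_i\cap\hat A_{i'}|\le4\E|A_i\cap A_{i'}|$. By the Bonferroni inequality and (\ref{eqoverlap}),
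$$
\E\Big|\bigcup_{i\le k}\hat A_i\Big|\ge(1-C\eps)jk\tau/g.
$$
If the starting point is uniformly distributed, the left side divided by $n$ is the probability that the union contains $x$.

Divide the first $m$ blocks into $\lfloor m/(h+k)\rfloor$ consecutive groups of $h+k$ blocks, discarding the remainder. By (\ref{eqmix}), whatever the earlier groups have done, one of the last $k$ sets $\hat A_i$ of a group contains $x$ with probability at least $(1-C\eps)jk\tau/(gn)$. Since $k\lfloor m/(h+k)\rfloor\ge(1-C\eps)m$, we obtain $\E[q_x^j]\le\exp(-ju(1-C\eps))$.
\end{proof}

\section{Proof of Theorems \ref{thmain} and \ref{thcons}}
\label{secproof}

We keep the notation and assumptions of the preceding section.

\begin{lemm}
\label{lemupper}
For $z\in[0,1]$ we have $\log\E z^{W_t}\le-(1-z)\alpha+O(e^{-cu})\alpha$.
\end{lemm}

\begin{proof}
Take $m=m_+$. Let $B$ be the set of endpoints of the first $m$ blocks, so that $|B|\le2m\le C\eps nu$. Set $\ell_i(x):=0$ if $x$ is an endpoint of block $i$, and otherwise set $\ell_i(x):=-\log(1-p_i(x))$. Let $\ell(x):=\sum_{i\le m}\ell_i(x)$. Then $q_x=e^{-\ell(x)}$ for $x\notin B$.

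By Lemma \ref{lemavoid}, $0\le\ell_i(x)\le p_i(x)+Cp_i(x)^2$. The variables $L_i:=\sum_x\ell_i(x)$ are independent and identically distributed, with values in $[0,CD^d]$. By (\ref{eqrange}) and (\ref{eqsquare}), $\E L_i\le(1+C\eps)\tau/g$. By Hoeffding's inequality,
$$
\Pr\Big[\sum_{i\le m}L_i>m(\E L_1+1)\Big]\le\exp(-cmD^{-2d}),
$$
which is negligible by (\ref{eqneg}). So outside an $\cF$-measurable event of negligible probability,
\begin{equation}
\sum_x\ell(x)\le(1+C\eps)nu.
\label{eqbudget}
\end{equation}
We condition on $\cF$ and assume (\ref{eqbudget}).

For $x\in B$ set $w_x:=\theta_x:=0$. For $x\notin B$ set
$$
w_x:=e^{-u}\max(1+u-\ell(x),0),\qquad\theta_x:=(1-z)w_x/q_x.
$$
Since $1+s\le e^s$, we have $w_x\le q_x$. Hence $\theta_x\le1-z$, and so $z^{W^{(m)}}\le\Pi$. Also $\mu_x=(1-z)w_x\le(1+u)e^{-u}$ and $|N_x|\le CD^d$, so the hypothesis of Theorem \ref{thgen} holds with $\delta=1/10$. By (\ref{eqbudget}),
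$$
\sum_xw_x\ge e^{-u}\Big((n-|B|)(1+u)-\sum_x\ell(x)\Big)\ge(1-C\eps u^2)\alpha.
$$

It remains to bound the double sum in (\ref{eqgen}). For distinct $x,y\notin B$, applying Lemma \ref{lemavoid} to each block gives $q_{xy}\le q_xq_y^{c_*}$. If $w_y>0$ then $q_y\ge e^{-1-u}$. Therefore
$$
\theta_x\theta_yq_{xy}\le w_xw_yq_y^{c_*-1}\le e(1+u)^2e^{-u}e^{-c_*u}.
$$
The double sum is thus at most $CD^du^2e^{-c_*u}\alpha$, which is $O(e^{-cu})\alpha$ because $D^d\le e^{c_*u/2}$.

By Theorem \ref{thgen}, on the event (\ref{eqbudget}) we have
$$
\E[z^{W^{(m)}}\mid\cF]\le\exp\left(-(1-z)\alpha+Ce^{-cu}\alpha\right).
$$
Taking expectations and using (\ref{eqsandwich}) completes the proof.
\end{proof}

\begin{lemm}
\label{lemlower}
For $z\in[e^{-4u},1]$ we have $\log\E z^{W_t}\ge-(1-z)\alpha-O(e^{-cu})\alpha$.
\end{lemm}

\begin{proof}
Take $m=m_-$ and $\delta:=e^{-u/2}$, and condition on $\cF$. Call $x$ {\em good} if $\sum_{y:|y-x|\le4D}q_y\le\delta$, and {\em bad} otherwise. Set $\theta_x:=1-z$ for good $x$ and $\theta_x:=0$ for bad $x$. For any $x$, either $N_x$ contains no good site, or all of $N_x$ lies within distance $4D$ of a good site. So the hypothesis of Theorem \ref{thgen} holds.

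Let $W'$ be the number of isolated bad sites, so that $z^{W^{(m)}}=\Pi z^{W'}$. By (\ref{eqtilt}), under the conditional law reweighted by $\Pi$, the mean of $W'$ is at most $2\sum_{x\ {\rm bad}}q_x$. By Jensen's inequality for that law, and (\ref{eqgen}),
\begin{equation}
\log\E[z^{W^{(m)}}\mid\cF]\ge-(1+5\delta)(1-z)\sum_xq_x-8u\sum_{x\ {\rm bad}}q_x.
\label{eqcond}
\end{equation}
By Lemma \ref{lemmoments}, $\E\sum_xq_x\le(1+O(e^{-cu}))\alpha$. By the same lemma and the Cauchy--Schwarz inequality,
$$
\E\sum_{x\ {\rm bad}}q_x\le\delta^{-1}\sum_x\sum_{y:|y-x|\le4D}\E[q_xq_y]\le CD^de^{-u/2}\alpha\le Ce^{-u/4}\alpha.
$$
Take expectations in (\ref{eqcond}) and use Jensen's inequality once more. This gives the asserted bound for $W^{(m)}$, and (\ref{eqsandwich}) transfers it to $W_t$.
\end{proof}

To reach $z=0$ we alter the path. Insertion of loops is also the basis of the lower bound on the exponent in \cite{LSX}. Here the loss is affordable because we apply it to a generating function with $z$ already very small.

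\begin{lemm}
\label{lemdetour}
For integers $k\ge0$ and $t\ge2k$, and $z\in(0,1]$,
$$
\E z^{W_{t-2k}}\le\exp(2dt\sqrt z)\,\Pr[W_t=0]+z^{k+1}.
$$
\end{lemm}

\begin{proof}
Let $s:=t-2k$, and take a path of length $s$ that misses exactly $j\le k$ sites. If $j\ge1$, some missed site is adjacent to a visited one. At a visit to the latter, insert a step to the missed site and a step back. Doing this $j$ times, according to a fixed rule, produces a path of length $s+2j\le t$ that misses nothing. The original path is recovered by deleting $2j$ steps, so each resulting path arises from at most $\binom{s+2j}{2j}$ originals. Hence
$$
\Pr[W_s=j]\le(2d)^{2j}\binom{s+2j}{2j}\Pr[W_{s+2j}=0]\le\frac{(2dt)^{2j}}{(2j)!}\Pr[W_t=0].
$$
Multiply by $z^j$ and sum over $j\le k$. The values $j>k$ contribute at most $z^{k+1}$ to $\E z^{W_s}$.
\end{proof}

{\em Proof of Theorem \ref{thmain}.}
Apply Lemma \ref{lemdetour} with $k=\lceil\alpha\rceil$ and $z=e^{-3u}$. Then $z^{k+1}$ is negligible, and $2dt\sqrt z=2dgue^{-u/2}\alpha$. Replacing $t$ by $t-2k$ reduces $u$ by $2k/(gn)=O(e^{-u/2})$, and multiplies $\alpha$ by $1+O(e^{-u/2})$. So after increasing $u_0$ we may use Lemma \ref{lemlower} at time $t-2k$. This gives
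$$
\log\Pr[W_t=0]\ge-\alpha-O(e^{-cu})\alpha.
$$
For $0\le z<e^{-4u}$ we have $\E z^{W_t}\ge\Pr[W_t=0]$ and $z\alpha\le e^{-4u}\alpha$. Hence the conclusion of Lemma \ref{lemlower} holds for all $z\in[0,1]$. Combined with Lemma \ref{lemupper}, this gives (\ref{eqmain}), once we reduce $c$ and increase $u_0$ to absorb the implicit constant. \qed

\medskip

{\em Proof of Theorem \ref{thcons}.}
Parts (a) and (c) are the case $z=0$ of Theorem \ref{thmain}, with $t=\lfloor\gamma gn\log n\rfloor$ and $t=\lfloor Kn\rfloor$ respectively.

For (b), the upper bound follows from $\Pr[W_t\le a\alpha]\le a^{-a\alpha}\E a^{W_t}$. For the lower bound, fix $z\in(0,a)$ and reweight $\Pr$ by $z^{W_t}$. By Theorem \ref{thmain}, the logarithmic moment generating function of $W_t$ under the new law is $\alpha z(e^s-1)+o(\alpha)$, for each $s$ near $0$. By Chernoff's bound, $W_t/\alpha\to z$ in probability under that law. So for $0<\eta<a-z$,
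$$
\Pr[W_t\le a\alpha]\ge\Pr[|W_t-z\alpha|\le\eta\alpha]\ge(1-o(1))z^{-(z-\eta)\alpha}\E z^{W_t}.
$$
Now use Theorem \ref{thmain} again, and let $\eta\downarrow0$ and then $z\uparrow a$. \qed

\section{Proof of Theorem \ref{thBM}}
\label{secBM}

Only the lower bounds need proof. In this section distances are Euclidean, $B(x,R)$ is a closed ball, and all limits are as $t\to\infty$. Fix $r\in(0,1)$, and set
$$
b:=\frac{dr^{d-2}}{d-2},\qquad\kappa:=\kappa_d(r\phi)^{d-2}=\frac{b\log t}t.
$$
Thus $J(r)=d/(d-2)-b$.

Following \cite{GdH}, we discretize by means of lattice animals. Divide $\T$ into closed cubes of side $s:=1/\lceil\sqrt d/\rho\rceil$, and set $k:=\lceil\omega_d(r\phi/s)^d\rceil$. By (\ref{eqrho}), $k=o(\log t)$. A {\em target} is a connected union of exactly $k$ of these cubes. Let $V$ be the set of targets. Each cube belongs to at most $e^{O(k)}=t^{o(1)}$ targets, so $|V|\le t^{d/(d-2)+o(1)}$.

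For large $t$ each target has diameter at most $\phi\log t$, and may be regarded as a subset of $\R^d$. Balls minimize capacity among compact sets of given volume (the Poincar\'e--Faber--Szeg\H{o} inequality; see \cite{Bandle}). Hence each target has capacity at least $\kappa$. For the potential theory used below, see \cite{PS}.

Divide time into consecutive {\em windows} of length $\log t+\sqrt t$. Say that a window {\em hits} a set if $X$ visits that set during the last $\sqrt t$ units of the window.

\begin{lemm}
\label{lemwindow}
Let $F$ be a target, or a ball of diameter at most $1/4$. Suppose $F$ has capacity at least $\kappa'$, where $\kappa'\le t^{-2/3}$. Given the path up to the start of a window, that window hits $F$ with probability at least $(1-o(1))\kappa'\sqrt t$, uniformly in $F$ and $\kappa'$.
\end{lemm}

\begin{proof}
Let $\nu$ be the equilibrium measure of $F$, scaled to have mass $\kappa'$. Its Newtonian potential is at most $1$. Let $f_v(\cdot,\cdot)$ be the transition density of $X$ over time $v$, and $T_F$ the hitting time of $F$. Every $y\in F$ is regular for $F$, so
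$$
f_v(w,y)=\mathbb{E}_w[f_{v-T_F}(X(T_F),y);\,T_F<v].
$$
Integrate over $w\in\T$, over $v\in(0,\sqrt t)$ and against $\nu(dy)$. For a uniformly distributed starting point this gives
$$
\kappa'\sqrt t\le\Pr[T_F<\sqrt t]\,\sup_{w\in F}\int\!\int_0^{\sqrt t}f_v(w,y)\,dv\,\nu(dy).
$$
For $w,y\in F$, the density $f_v(w,y)$ exceeds the Euclidean heat kernel by at most a constant. So the supremum is at most $1+O(\kappa'\sqrt t)=1+o(1)$. Finally, $f_{\log t}\ge1-o(1)$ uniformly.
\end{proof}

\begin{lemm}
\label{lemtargets}
The probability that $X[0,t]$ meets every target is at least $\exp(-t^{J(r)+o(1)})$.
\end{lemm}

\begin{proof}
Fix $\eta\in(0,1/4)$ and $\zeta>0$ with $\zeta<\min(b/4,1/(3d))$. A further condition on $\zeta$ is imposed below. Set $R:=\phi t^\zeta$. Define $\sigma_i$ and $Y_i$ as in Section \ref{secblocks}, using balls of radius $R$ in place of boxes, and let $\cF$ be generated by $(Y_i)_{i\ge0}$. The mean duration of a block is $R^2/d$. Set
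$$
m:=\lfloor(1-\eta)dt/R^2\rfloor=t^{J(r)+b-2\zeta+o(1)}.
$$
By Bernstein's inequality, for some $c_\eta>0$,
\begin{equation}
\Pr[(1-2\eta)t\le\sigma_m\le t]\ge1-2e^{-c_\eta m}.
\label{eqBtime}
\end{equation}

Let $A_i\subset V$ be the set of targets met by block $i$. Given $\cF$, these sets are independent. We apply Theorem \ref{thgen} with $\theta\equiv1$, and with $F\sim F'$ if the targets $F$ and $F'$ are within distance $2R$ of each other. Each target is related to at most $t^{d\zeta+o(1)}$ targets. By Lemma \ref{lemwindow} and (\ref{eqBtime}), $\E q_F\le t^{-(1-2\eta)b+o(1)}$ uniformly in $F$. By Markov's inequality, with probability at least $3/4$,
\begin{equation}
\sum_{F\in V}q_F\le t^{J(r)+2\eta b+o(1)}.
\label{eqBsum}
\end{equation}

We claim that for some $c_0>0$, depending only on $d$ and $r$,
\begin{equation}
\Pr\Big[\max_{F\in V}q_F\le t^{-c_0}\Big]\to1.
\label{eqBmax}
\end{equation}
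Fix a target $F$ and a point $x\in F$. Let $M:=tR^{d-2}$, so that $M\ge t^{\zeta(d-2)}$ for large $t$. Below, $c$ denotes positive constants depending only on $d$. Call an event {\em very likely} if its complement has probability decaying faster than every power of $t$, uniformly in $F$.

Apply Lemma \ref{lemwindow} to $B(x,R/8)$, and use Chernoff's bound. It is very likely that at least $cM$ windows ending before time $t/2$ hit this ball. It is also very likely that $\sigma_m\ge t/2$ and that each of the first $m$ blocks lasts less than one unit of time. In that case hits in different windows occur in different blocks, so at least $cM$ indices $i<m$ have $Y_i\in B(x,9R/8)$.

Suppose $Y_i$ lies in $B(x,9R/8)$ but not in $B(x,3R/4)$. Then $Y_{i+1}$ is uniformly distributed on a sphere of radius $R$ that passes within $R/4$ of $x$. It therefore lies in $B(x,3R/4)$ with conditional probability at least $c$. Apply Chernoff's bound to the successive visits of $(Y_i)$ to $B(x,9R/8)$. We find it very likely that at least $cM$ indices $i<m$ have $Y_i\in B(x,3R/4)$.

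For such an index, $F\subset B(Y_i,4R/5)$ when $t$ is large. Let $\nu$ be the equilibrium measure of $F$ scaled to have mass $\kappa$, and let $G_i$ be the Green function of $B(Y_i,R)$. The potential $\int G_i(\cdot,y)\nu(dy)$ is at most $1$, is harmonic in the ball away from $F$, and vanishes on the boundary of the ball. So Brownian motion from $Y_i$ meets $F$ before leaving the ball with probability at least $\int G_i(Y_i,y)\nu(dy)\ge c\kappa R^{2-d}$. On $B(Y_i,4R/5)$ the Poisson kernel of the ball is at least $c$ times its value at the centre. Hence this bound survives conditioning on the exit point, and
$$
\Pr[F\in A_{i+1}\mid\cF]\ge c\kappa R^{2-d}.
$$
It is thus very likely that $q_F\le\exp(-cM\kappa R^{2-d})=t^{-cb}$. A union bound over $F$ gives (\ref{eqBmax}).

Now require also that $d\zeta<c_0$. For large $t$, with probability at least $1/2$, both (\ref{eqBsum}) and the event in (\ref{eqBmax}) hold. The hypothesis of Theorem \ref{thgen} is then satisfied with $\delta=1/10$. So the first $m$ blocks meet every target with probability at least $\exp(-t^{J(r)+2\eta b+o(1)})$. Since $2\eta b<b/2<b-2\zeta$, the exceptional probability in (\ref{eqBtime}) is of smaller order than this. As $\eta$ is arbitrary, the lemma follows.
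\end{proof}

{\em Proof of Theorem \ref{thBM}.}
Suppose $X[0,t]$ meets every target. The cubes have diameter at most $\rho$, so any cube that meets $O_t$ is disjoint from $X[0,t]$. The cubes meeting a given component of $O_t$ have a connected union. There are fewer than $k$ of them, since otherwise this union would contain a target. Hence $v(t)\le(k-1)s^d<\omega_d(r\phi)^d$.

Moreover each component has diameter at most $\phi\log t$, and may be regarded as a subset of $\R^d$. Balls minimize the principal Dirichlet eigenvalue for given volume (the Faber--Krahn inequality; see \cite{Bandle}), so $\lambda(t)\ge\lambda_d(r\phi)^{-2}$. Finally, $O_t$ contains no open ball of radius $r\phi$. Therefore $\rho_{\rm in}(t)<r\phi+\rho$, which is less than $r'\phi$ for any fixed $r'>r$ and all large $t$. Part (a) now follows from Lemma \ref{lemtargets} and the continuity of $J$.

For (b), let $0<a'<a$ and take $t:=a'\kappa_d^{-1}\eps^{2-d}\log(1/\eps)$. Then $(\eps/\phi(t))^{d-2}\to a'/d$ as $\eps\downarrow0$. If $r^{d-2}<a'/d$ and $\eps$ is small, the event $\{\rho_{\rm in}(t)<r\phi\}$ implies $\cC^*_\eps\le t$. By part (a), this event has probability
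$$
\exp(-t^{J(r)+o(1)})=\exp(-\eps^{-d(1-r^{d-2})+o(1)}).
$$
Letting $r^{d-2}\uparrow a'/d$ and then $a'\uparrow a$ completes the proof. \qed

\end{document}
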